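\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\def\A{\mathbb A}\def\F{\mathbb F}\def\P{\mathbb P}
\def\Q{\mathbb Q}\def\Z{\mathbb Z}
\def\cA{\mathcal A}\def\cD{\mathcal D}\def\cE{\mathcal E}
\def\cF{\mathcal F}\def\cL{\mathcal L}\def\cN{\mathcal N}
\def\cO{\mathcal O}\def\cQ{\mathcal Q}\def\cV{\mathcal V}
\def\cX{\mathcal X}\def\cZ{\mathcal Z}
\def\fJ{\mathfrak J}\def\fm{\mathfrak m}
\def\eps{\epsilon}\def\ev{\mathrm{ev}}
\DeclareMathOperator{\Sq}{Sq}

\title[Jets and rationality of cubics]{Jets and the rationality problem for\\ cubic hypersurfaces in odd characteristic}
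\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that a ruled smooth cubic hypersurface over a field of characteristic different from two carries a non-trivial primitive algebraic cycle. The proof works with jets and quasimaps, and uses neither resolution of singularities nor weak factorization.

Consequently, in every odd characteristic, all smooth cubics of odd dimension and very general cubics of even dimension at least four are irrational.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Consider a smooth cubic hypersurface $Y\subset\P^{d+1}$ of dimension $d\ge3$ over a field $k$, with hyperplane class $h$. It is \emph{ruled} if it is birational to a product $B\times\P^1$, as every rational cubic is. Extending Hassett's term for fourfolds \cite{Has}, we call $Y$ \emph{special} if some algebraic cycle on $Y_{\bar k}$ is not numerically equivalent to a rational multiple of a power of $h$. Only cubics of even dimension can be special.

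The literature on rationality of $Y$ divides according to dimension:
\begin{itemize}
\item $d=3$: $Y$ is irrational. This is due to Clemens and Griffiths \cite{CG} over $\mathbb C$, to Murre \cite{Mur} in odd characteristic, and to Ciurca \cite{Ciu} in characteristic two.

\item $d=4$: Galkin and Shinder \cite[Section 7]{GS} proved that a rational cubic fourfold in characteristic zero is special, provided that $[\A^1]$ is not a zero divisor in the Grothendieck ring. Borisov \cite{Bor} disproved this hypothesis. Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY} later obtained the conclusion unconditionally from quantum cohomology. Gu\'er\'e \cite{Gue} showed that a rational complex cubic fourfold has an associated $K3$ surface; according to \cite{OAI} the converse fails.

\item $d\ge5$: there are rational special cubics in each even dimension. Galkin and Shinder gave a necessary condition for rationality \cite[Theorem 7.1]{GS}, under the same two assumptions as for $d=4$, and left open whether it is ever violated.
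\end{itemize}

All these obstructions for $d\ge4$ rest on weak factorization, and so are confined to characteristic zero. In positive characteristic even resolution of singularities is unknown for fourfolds. Degeneration methods \cite{Kol,Sch,Hot,BBPZ} now reach very general hypersurfaces of every degree at least four, but they do not treat cubics.

\medskip

We remove the hypothesis on $[\A^1]$ from the irrationality theorems of Galkin and Shinder, and extend them to all dimensions and all odd characteristics (Theorem \ref{thm-main}):
\begin{quote}
\emph{If $\operatorname{char}k\ne2$, then every ruled smooth cubic hypersurface of dimension $d\ge3$ over $k$ is special.}
\end{quote}
Thus a very general cubic fourfold in characteristic $3,5,7,\dots$ is irrational. The same holds in each higher even dimension, and in odd dimension it holds for every smooth cubic, for instance for the Fermat cubic fivefold over $\overline{\F}_5$ (Corollary \ref{cor-main}).

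Specialness is not necessary for stable rationality, since Tschinkel and Zhang \cite{TZ} found stably rational smooth cubics in every dimension $d\ge3$. We do not decide whether a very general cubic is stably irrational, as is known for complex threefolds \cite{EGS}. Our argument also leaves out characteristic two, and it does not produce a $K3$ surface when $d=4$.

\medskip

Here is the idea of the proof. The curves of a ruling are singled out by conditions on their jets at the points where they meet the base locus of the birational map. We leave this base locus unresolved. We take the closure of the conditions as the points collide, and pull it back to spaces of quasimaps. The result is a module $M$ over a ring of $q$-difference operators, which deforms the hypergeometric module of the cubic.

If $Y$ is not special, a relation at roots of unity forces this deformation to be trivial up to an automorphism of the ring. The hypergeometric equation of a cubic has a constant solution at $q=-1$. It follows that the leading terms of $M$ carry a linear functional whose values have coefficients in a polynomial ring $\F_2[z]$. We then compute one such coefficient from the ruling, and find $1/z$.

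\medskip

Several ingredients are borrowed. The use of quantum invariants against rationality follows \cite{KKPY}. The quasimap pairing of Proposition \ref{prop-lattice} and the reconstruction in Proposition \ref{prop-trivial} are modelled on the work of Givental \cite{Giv1,Giv2}. The role of Adams operations at roots of unity goes back to \cite{GT}, and Section \ref{sec-adams} adapts quantum Steenrod and Adams operations \cite{SW,BL} to singular local conditions. We also use factorization in the sense of \cite{BD}, the change of variables for jets \cite{DL}, the quantum dilogarithm at roots of unity \cite{FG}, and Brosnan's construction of Steenrod operations \cite{Bro}.

\medskip

Section \ref{sec-equiv} collects facts from equivariant intersection theory. In Section \ref{sec-jets} we attach the module $M$ to an arbitrary system of local conditions. Section \ref{sec-adams} proves the relation at roots of unity, and Section \ref{sec-module} derives the functional from it. In Section \ref{sec-ruling} we study the local conditions coming from a ruling. The main theorem is proved in Section \ref{sec-rational}.

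Until Theorem \ref{thm-main}, the field $k$ is algebraically closed, $\operatorname{char}k\ne2$, and $Y$ is \emph{not special}.

\section{Equivariant $K$-theory and Chow groups}\label{sec-equiv}

\subsection{Generalities}

The group $T=\mathbb G_m$ acts on $\A^1\subset\P^1$ by rescaling the coordinate $t$. Let $q$ be the character of the function $t$, and put $z=c_1(q^{-1})$. For a $T$-scheme $X$ we write $K'_T(X)$ for the Grothendieck group of equivariant coherent sheaves and $CH^T(X)$ for the equivariant Chow group \cite{EG}. The $\Z[z]$-module $CH^T(X)$ is generated by the invariant subvarieties $V$. The relations say that the divisor of a rational eigenfunction on $V$ equals $[V]$ times the first Chern class of its character \cite[Theorem 2.1]{Bri}.

A morphism $\varphi$ of derived schemes or stacks is \emph{quasi-smooth} if its tangent complex is perfect and lies in degrees $\le1$. Such a morphism has pullbacks $\varphi^*$ on $K'_T$ and $\varphi^!$ on $CH^T$. They are functorial, commute with proper pushforward in derived cartesian squares, and correspond under Riemann--Roch up to a Todd class \cite{Man,Qu,Kh}.

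\subsection{Localization}

Pushforward from $X^T$ is an isomorphism on $K'_T\otimes\Q(q)$ and on $CH^T\otimes\Q[z^{\pm1}]$ \cite{Th,Bri}. We write $\xi_F$ for the component of a class $\xi$ at a connected component $F$ of $X^T$. Let $\varphi\colon X\to X'$ be an equivariant quasi-smooth morphism of quasi-projective derived schemes, which sends $F$ to a smooth component $F'$ of the derived fixed locus. Let $N$ be the moving part of the tangent complex of $\varphi$ along $F$. The virtual localization formula \cite{GP,Qu} for $X\times_{X'}F'$ gives
\begin{equation}\label{eq-loc}
(\varphi^*\xi)_F=(\varphi|_F)^*\xi_{F'}\big/\lambda_{-1}(N^\vee).
\end{equation}

We also localize with respect to $\mu_2\subset T$. Note that $CH^{\mu_2}(X)=CH^T(X)/(2z)$, so the two groups agree modulo $2$.

\begin{lemma}\label{lem-mu2}
1) For a $\mu_2$-scheme $X$, pushforward is an isomorphism
\[
CH(X^{\mu_2})\otimes\F_2[z^{\pm1}]\simeq (CH^{\mu_2}(X)/2)[z^{-1}].
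\]

2) If $X$ is a quasi-projective $T$-scheme and $X^{\mu_2}$ is one point $o$, then $\xi_o\in\Z_{(2)}[z^{\pm1}]$ for all $\xi\in CH^T(X)$.
\end{lemma}
\begin{proof}
Both parts follow from the localization sequence. In 1), the action on the complement of $X^{\mu_2}$ is free, so $z$ is nilpotent on its Chow groups and higher Chow groups. In 2), $X\setminus\{o\}$ has a finite stratification with an invertible function of odd weight on each stratum. Hence a power of $z$ times an odd integer kills $CH^T(X\setminus\{o\})$.
\end{proof}

\section{Jets and quasimaps}\label{sec-jets}

\subsection{Definitions and first properties}

Let $G$ be the equation of $Y$. A \emph{jet} on a finite subscheme $\Delta\subset\P^1$ is a line bundle $\cL$ on $\Delta$ with an element $f\in H^0(\cL)^{d+2}$ such that $G(f)=0$. A \emph{base point} is a point where $f$ vanishes. Jets without base points are morphisms $\Delta\to Y$. For $\Delta=m[0]$ these form a smooth scheme $Y_m$, a tower of affine bundles over $Y$.

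The space $\cQ_e$ of \emph{quasimaps} of degree $e$ is the derived zero locus of the $3e+1$ coefficients of $G(f)$ in $\P(H^0(\P^1,\cO(e))^{d+2})$. Restriction defines a morphism $\ev$ from $\cQ_e$ to the stack of jets on $\Delta$. We denote by $\cL_c$ the fibre of the universal line bundle at a point $c$.

\begin{lemma}
Stacks of jets are local complete intersections of the expected dimension, and $\ev$ is quasi-smooth. The same holds when $\Delta$ moves in a family.
\end{lemma}
\begin{proof}
Consider the solutions $f\in(k[t]/t^m)^{d+2}$ of $G(f)=0$ that vanish to order $j$. They form a set of dimension $(d+1)m-(d-1)j$ if $3j<m$, and $(d+2)(m-j)$ otherwise. Neither number exceeds $(d+1)m$. The tangent complex of $\ev$ at $f$ is
\[
R\Gamma\bigl(\P^1,[\cO\xrightarrow{f}\cL^{d+2}\xrightarrow{dG}\cL^{\otimes3}](-\Delta)\bigr),
\]
with the middle term in degree $0$. Since $Y$ is smooth and $f\ne0$, the cokernel of $dG$ is torsion. So the second cohomology vanishes; compare \cite{CKM}.
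\end{proof}

\subsection{Local conditions}\label{subsec-local}

Fix integers $n\ge1$ and $k_0,\dots,k_l$. A \emph{coloured divisor} of degree $\gamma=(\gamma_0,\dots,\gamma_l)$ is a tuple $D=(D_0,\dots,D_l)$ of effective divisors of these degrees. Put $|D|=\sum D_i$ and $|\gamma|=\sum\gamma_i$. Let $S_\gamma\subset\bar S_\gamma$ be the spaces of coloured divisors on $\A^1$ and on $\P^1$. Let $\bar\fJ_\gamma\to\bar S_\gamma$ be the stack of jets on $n|D|$, and let $\fJ_{m,\gamma}\to S_\gamma$ be the stack of jets on $m[0]+n|D|$.

Addition of divisors is \'etale on the locus of disjoint pairs $(D,D')$, and a jet on a disjoint union is a pair of jets. Over this locus $\bar\fJ_{\gamma+\gamma'}$ is therefore identified with $\bar\fJ_\gamma\times\bar\fJ_{\gamma'}$. Where also $0\notin D'$, the stack $\fJ_{m,\gamma+\gamma'}$ is identified with $\fJ_{m,\gamma}\times\bar\fJ_{\gamma'}$. We refer to these identifications as \emph{factorization}.

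\begin{definition}
A system of local conditions is a collection of reduced closed $PGL_2$-invariant substacks $\cZ_\gamma\subset\bar\fJ_\gamma$ of pure codimension $\sum(k_i+1)\gamma_i$, such that $\cZ_0$ is a point and factorization identifies $\cZ_{\gamma+\gamma'}$ with $\cZ_\gamma\times\cZ_{\gamma'}$.
\end{definition}

We fix such a system. It may be arbitrarily singular.

\begin{definition}
A $\cZ$-sheaf of length $m$ is a collection $\cA$ of $T$-equivariant coherent sheaves $\cA_\gamma$ on $\fJ_{m,\gamma}$, with equivariant isomorphisms $\cA_{\gamma+\gamma'}\simeq\cA_\gamma\boxtimes\cO_{\cZ_{\gamma'}}$ under factorization, compatible with splitting $D'$ into two parts.

A $\cZ$-cycle of length $m$ is a collection $A$ of $T$-invariant cycles $A_\gamma$ on $\fJ_{m,\gamma}$, with $A_{\gamma+\gamma'}=A_\gamma\times[\cZ_{\gamma'}]$ under factorization. It has codimension $j$ if each $A_\gamma$ has codimension $j+\operatorname{codim}\cZ_\gamma$.
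\end{definition}

The $\cZ$-sheaves of a given length form an abelian category. The sheaves $\cO_{\cZ_\gamma}$ form a $\cZ$-sheaf $\cO_\cZ$ of length $0$. For an integral invariant substack $V\subset\fJ_{m,0}$, let $V_\gamma$ be the closure of the part of $V\times\cZ_\gamma$ that lies over $\{0\notin D\}$. The $V_\gamma$ form a $\cZ$-cycle $\langle V\rangle$, and their structure sheaves form a $\cZ$-sheaf $\cO_{\langle V\rangle}$.

The following constructions are compatible with factorization:
\begin{itemize}
\item The line bundles $\cL_0$ and $\cO(D_i)_0$.
\item The closed embedding $\iota_i$ that adds the point $0$ to $D_i$. It turns length $m+n$ into length $m$, and its image is $\{0\in D_i\}$.
\item The truncation $\pi\colon\fJ_{m+1,\gamma}\to\fJ_{m,\gamma}$.
\item For $m\ge3$, the morphism $\beta\colon(\cL,f)\mapsto(\cL([0]),f)$, locally $f\mapsto tf$. It maps $\fJ_{m,\gamma}$ to its closed substack $\fJ'_{m,\gamma}=\{f(0)=0\}$.
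\end{itemize}
Up to unipotent automorphism groups, the source of $\pi$ is cut out in an affine bundle over the target by one coefficient of $G(f)$. The source of $\beta$ is cut out in the same way by three successive coefficients. Each coefficient is a section of a product of powers of $\cL_0$, $\cO(D_i)_0$ and $q$. In particular $\pi$ and $\beta$ are quasi-smooth. The homology sheaves of a derived pullback of a $\cZ$-sheaf are $\cZ$-sheaves, and we write $\pi^*\cA$, $\beta^*\cA$ for their alternating sums.

\begin{lemma}\label{lem-cycles}
1) A $\cZ$-cycle $A$ is a linear combination, finite in each degree $\gamma$, of cycles $\iota_{i_1*}\cdots\iota_{i_s*}\langle V\rangle$ contained in the support of $A$.

2) The pullbacks $\pi^!A$ and $\beta^!A$ are combinations of $\cZ$-cycles lying over the support of $A$. The coefficients are integral polynomials in $z$, $c_1(\cL_0)$ and $c_1(\cO(D_i)_0)$.
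\end{lemma}
\begin{proof}
1) If $\gamma$ is minimal with $A_\gamma\ne0$, then by factorization $A_\gamma$ lies over the point $D=\gamma[0]$. Subtract the cycles generated by its components, and repeat.

2) By 1) it is enough to cut $\langle V\rangle$ by one of the sections above. If the section vanishes on $V$, it vanishes on every $V_\gamma$, and we multiply by its Chern class. Otherwise its divisors on the $V_\gamma$ form a $\cZ$-cycle.
\end{proof}

\subsection{The series $J$}

Let $p=[\cO_Y(-1)]$. As $Y$ is not special, $K(Y)\otimes\Q$ modulo numerical equivalence is $\Q[p]/(1-p)^{d+1}$. Introduce variables $Q$ and $\eps=(\eps_0,\dots,\eps_l)$, and put
\[
\cV=\bigl(\Q(q)[p]/(1-p)^{d+1}\bigr)[[Q,\eps]],\qquad \fm=(Q,\eps).
\]
The coefficient of a monomial $\mu=Q^e\eps^\gamma$ in a series $v$ is denoted by $v_\mu$. The operators $P$ and $P_i$ multiply this coefficient by $pq^e$ and by $q^{\gamma_i}$ respectively.

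The quasimaps $f=xt^e$, with $x$ constant, and the divisor $D=\gamma[0]$ form a fixed component $F\simeq Y$ of $\cQ_e\times S_\gamma$. For a $\cZ$-sheaf $\cA$ define
\[
J(\cA)=\sum_{e,\gamma}Q^e\eps^\gamma\,(\ev^*\cA_\gamma)_F\in\cV,\qquad J=J(\cO_\cZ).
\]
Tensoring $\cA$ with $\cL_0^{-1}$ or with $\cO(-D_i)_0$ applies $P$ or $P_i$ to $J(\cA)$. Functoriality and base change give
\begin{equation}\label{eq-rules}
J(\pi^*\cA)=J(\cA),\quad J(\iota_{i*}\cA)=\eps_iJ(\cA),\quad J(\cA)=QJ(\beta^*\cA),
\end{equation}
the last for sheaves on $\fJ'$. Here we use that $\cQ_{e-1}$ is the derived preimage of $\fJ'$. Indeed, when $f$ is divisible by $t$, the three lowest coefficients of $G(f)$ vanish identically, and they are omitted from the equations of both spaces.

\begin{example}\label{ex-I}
At $\eps=0$ there are no local conditions, and $J$ is the hypergeometric series
\[
I=\sum_{e\ge0}Q^e\,\frac{\prod_{j=1}^{3e}(1-p^3q^j)}{\prod_{j=1}^{e}(1-pq^j)^{d+2}}.
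\]
It is annihilated by the operator
\[
L=(1-P)^{d+1}-Q(1+qP+q^2P^2)(1-qP^3)(1-q^2P^3).
\]
\end{example}

Let $R$ be the localization of $\Z[q]$ at the ideal $(2,q-1)$, and let $\Lambda=R[[Q,\eps]]$. Let $\cD$ be the ring of operators $\sum_\mu\mu X_\mu$ with $X_\mu\in R[P^{\pm1},P_i^{\pm1}]$.

\begin{proposition}\label{prop-lattice}
The $\Lambda$-module $M=\cD J$ is free with basis $J,PJ,\dots,P^dJ$. It contains $J(\cA)$ for every $\cZ$-sheaf $\cA$.
\end{proposition}
\begin{proof}
Put $(v,v')=\chi(Y,v(q)v'(q^{-1}))$. By factorization and \'etale descent, $\cA_\gamma$ extends to a sheaf $\bar\cA_\gamma$ over $\bar S_\gamma$, using $\cO_\cZ$ for the part of $D$ near $\infty$. We claim that
\begin{equation}\label{eq-pairing}
(J(\cA),P^jJ)=\sum_{e,\gamma}Q^e\eps^\gamma\,
\chi\bigl(\cQ_e\times\bar S_\gamma,\ \ev^*\bar\cA_\gamma\otimes\cL_\infty^{-j}\bigr).
\end{equation}
The fixed components are the copies of $Y$ given by $f=xt^{e'}$ and $D=\gamma'[0]+\gamma''[\infty]$, where $e=e'+e''$ and $\gamma=\gamma'+\gamma''$. We may factor $\ev$ through jets of length greater than $3e$ at both $0$ and $\infty$. Near our component, the class is then pulled back from an external product on two schemes of non-zero jets modulo scalars. The corresponding fixed components of these two schemes are again copies of $Y$.

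The moving part of the tangent complex of $\cQ_e\times\bar S_\gamma$ splits according to the sign of the weight. One summand is the moving part for $\cQ_{e'}\times S_{\gamma'}$. The other is the moving part for $\cQ_{e''}\times S_{\gamma''}$ with $q$ inverted. By \eqref{eq-loc}, the contribution of the component is the product of the corresponding coefficients of $J(\cA)(q)$ and $(P^jJ)(q^{-1})$. This proves \eqref{eq-pairing}.

The right side of \eqref{eq-pairing} lies in $\Lambda$. In particular the matrix $(P^iJ,P^jJ)$, $0\le i,j\le d$, has entries in $\Lambda$. It is invertible over $\Lambda$, because $\chi(Y,(1-p)^s)$ equals $3$ for $s=d$ and $0$ for $s>d$. The $P^iJ$ form a basis of $\cV$ over $\Q(q)[[Q,\eps]]$, and we conclude that the coordinates of $J(\cA)$ lie in $\Lambda$. This applies in particular to the images of $J$ under monomials in $P^{\pm1},P_i^{\pm1}$.
\end{proof}

\subsection{Leading terms}\label{subsec-leading}

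Put $p=e^{-h}$ and $q=e^{-z}$, and assign degrees
\[
\deg h=\deg z=1,\qquad\deg Q=d-1,\qquad\deg\eps_i=-k_i.
\]
A series has \emph{order} $\ge j$ if its expansion in $h$ and $z$ contains only terms of degree $\ge j$. The operators $\theta=1-P$ and $\theta_i=1-P_i$ raise the order by one. Their leading terms are $\bar\theta=h+zQ\partial_Q$ and $\bar\theta_i=z\eps_i\partial_{\eps_i}$.

For a $\cZ$-cycle $A$ we define $\bar J(A)$ by the same formula as $J(\cA)$, in Chow groups. We put $\bar J=\bar J([\cZ])$. The analogues of \eqref{eq-rules} hold, and $c_1(\cL_0)$, $c_1(\cO(D_i)_0)$ act as $\bar\theta$, $\bar\theta_i$.

Suppose that the cycle $A$ of a $\cZ$-sheaf $\cA$ has codimension $j$. Then $\bar J(A)$ is homogeneous of degree $j$. By Riemann--Roch, $J(\cA)$ has order $\ge j$, with leading term $\bar J(A)$. If an element $\sum c_i\theta^iJ$ of $M$ has order $\ge j$, then $c_i$ has order $\ge j-i$, because $\theta^iJ\equiv(1-p)^i$ modulo $\fm$. Consequently
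\[
\bar M=\bigoplus_{i=0}^d\Z_{(2)}[z][[Q,\eps]]\cdot\bar\theta^i\bar J
\]
contains every $\bar J(A)$, and is stable under $\bar\theta$ and the $\bar\theta_i$.

\section{The Adams relation}\label{sec-adams}

\subsection{The relation at roots of unity}

Let $r>1$ be a power of $2$. Let $\Phi_r\in R$ be the cyclotomic polynomial and $\zeta$ a root of it. Raising $Q,\eps_i,P,P_i$ to the $r$-th power defines a ring homomorphism $\Psi^r$ from the commutative ring $\cD/(q-1)$ to the centre of $\cD/\Phi_r$.

Given a $\cZ$-sheaf $\cA$ of length $m$, place a copy of it at each $r$-th root of unity $c\in\A^1$, using the coordinate $t/c-1$. Use $\cO_\cZ$ for the rest of $D$. By \'etale descent we get $\mu_r$-equivariant sheaves $\cA^{(r)}_\gamma$ on the stacks of jets on $m\sum_c[c]+n|D|$, for $D\in\bar S_\gamma$. Define $\Theta(\cA)\in M/\Phi_rM$ by requiring, for $0\le j\le d$,
\begin{equation}\label{eq-Theta}
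(\Theta(\cA),P^jJ)=\sum_{e,\gamma}Q^e\eps^\gamma\,
\chi\bigl(\cQ_e\times\bar S_\gamma,\ \ev^*\cA^{(r)}_\gamma\otimes\cL_\infty^{-j}\bigr)\Big|_{q=\zeta}.
\end{equation}
The Euler characteristics here lie in the representation ring $\Z[q]/(q^r-1)$ of $\mu_r$.

\begin{theorem}\label{thm-adams}
If $J(\cA)=\sum_{j=0}^dc_jP^jJ$ with $c_j\in\Lambda$, then $\Theta(\cA)=\sum_{j=0}^d\Psi^r(c_j)P^{rj}J$.
\end{theorem}
\begin{proof}
Let $\delta(\cA)$ be the difference of the two sides.

\emph{Step 1: formal properties.} A short exact sequence of $\cZ$-sheaves induces a filtration of $\cA^{(r)}$. Its graded pieces are indexed by words of length $r$ in two letters, which $\mu_r$ permutes cyclically. Only the two constant words contribute at $q=\zeta$. So $\Theta$ is additive.

The same argument applies to the homology of a derived pullback, by the K\"unneth formula. The constant word in homological degree $j$ contributes with the sign $(-1)^{jr}(-1)^{j(r-1)}=(-1)^j$. As in \eqref{eq-rules} we obtain
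\[
\Theta(\pi^*\cA)=\Theta(\cA),\quad\Theta(\iota_{i*}\cA)=\eps_i^r\Theta(\cA),\quad\Theta(\cA)=Q^r\Theta(\beta^*\cA),
\]
and hence the same rules for $\delta$. We may therefore assume $m\ge3$.

The norm of $\cL$ along the divisor $t^r=s$ deforms $\bigotimes_c\cL_c$ equivariantly to $\cL_0^r$, and likewise for $\cO(D_i)$. Let $X$ be a monomial in $P^{\pm1},P_i^{\pm1}$, and let $X\cO_\cZ$ be the corresponding twist of a pullback of $\cO_\cZ$. Then \eqref{eq-pairing} gives
\begin{equation}\label{eq-monomial}
\Theta(X\cO_\cZ)=\Psi^r(X)J.
\end{equation}
In particular $\delta(P^j\cO_\cZ)=0$ for $0\le j\le d$.

\emph{Step 2: reduction to $K(Y)$.} Suppose that $\delta(\cA)\equiv0$ modulo $\fm^b$ for all $\cA$. We work modulo $\fm^{b+1}$, and show that $\delta$ vanishes there too. By Step 1, $\delta$ kills the $\cZ$-sheaves supported scheme-theoretically on $\fJ'$, or on one of the divisors $\{0\in D_i\}$. Let $\mathfrak U$ be the complement of all these substacks. On $\mathfrak U$ we have $\cA_\gamma=(\cA_0|_{Y_m})\boxtimes\cO_{\cZ_\gamma}$.

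If $\cA_0|_{Y_m}=0$, then a product of powers of the ideals of these substacks kills $\cA_\gamma$ for $|\gamma|\le b$. Filtering $\cA$ accordingly, we get $\delta(\cA)=0$. If $\cA$ and $\cA'$ have isomorphic restrictions to $Y_m$, consider the sections of $\cA\oplus\cA'$ whose two components agree on $\mathfrak U$. They form a $\cZ$-sheaf, and its projections are isomorphisms on $\mathfrak U$. So $\delta(\cA)=\delta(\cA')$.

Every equivariant coherent sheaf on $Y_m$ is such a restriction. Indeed, extend it to a sheaf $\cF$ on $\fJ_{m,0}$, and take the underived pullbacks of $\cF\boxtimes\cO_{\cZ_\gamma}$ to $\fJ_{m,\gamma}$. A subsheaf $\cF'\subset\cA_0|_{Y_m}$ lifts as well: take the sections of $\cA$ that lie in $\cF'\boxtimes\cO_\cZ$ on $\mathfrak U$. Thus $\delta$ factors through a homomorphism on $K'_T(Y_m)=K(Y)[q^{\pm1}]$. It is insensitive to twisting by $q$, so it factors through $K(Y)$.

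\emph{Step 3: numerical equivalence.} Let $\mathcal W_\gamma\subset Y\times\fJ_{m,\gamma}$ be the closure of the graph of $f\mapsto f(0)$ on $(Y_m\times\cZ_\gamma)\cap\mathfrak U$. For a vector bundle $\cE$ on $Y$, the direct images of $\cE\otimes\cO_{\mathcal W_\gamma}$ form a $\cZ$-sheaf $\cA_\cE$, whose restriction to $Y_m$ is the pullback of $\cE$. The group $K(Y)$ is generated by bundles so positive that the higher direct images vanish for $|\gamma|\le b$.

For such $\cE$ we can compute \eqref{eq-pairing} and \eqref{eq-Theta} by pushing forward to $Y$ and to $Y^r$. Their coefficients take the form
\[
\chi(Y,\cE\otimes\eta)\qquad\text{and}\qquad\chi(Y^r,\cE^{\boxtimes r}\otimes\eta')|_{q=\zeta},
\]
with equivariant classes $\eta,\eta'$ independent of $\cE$. By the Lefschetz fixed point formula \cite{Th}, the second expression equals $\chi(Y,\psi^r(\cE)\,\eta'')$, where $\psi^r$ is the usual Adams operation and $\eta''\in K(Y)\otimes\Q(\zeta)$. Both expressions are thus linear in the numerical class of $\cE$.

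Since $Y$ is not special, the classes $1,p,\dots,p^d$ span $K(Y)\otimes\Q$ modulo numerical equivalence. On these $\delta$ vanishes by Step 1. The target of $\delta$ is torsion-free, so $\delta\equiv0$ modulo $\fm^{b+1}$.
\end{proof}

\begin{corollary}[The Adams relation]\label{cor-adams}
If $X\in\cD$ and $XM\subset(q-1)M$, then $\Psi^r(X)M\subset\Phi_rM$.
\end{corollary}
\begin{proof}
The map $\sum c_jP^jJ\mapsto\sum\Psi^r(c_j)P^{rj}J$ is defined on $M/(q-1)M$. By the theorem and \eqref{eq-monomial}, it sends $XJ$ to $\Psi^r(X)J$ for every $X$. So under our assumption $\Psi^r(X)$ kills $J$ modulo $\Phi_r$. It is central modulo $\Phi_r$, and $J$ generates $M$.
\end{proof}

\subsection{The square of a subvariety}\label{subsec-square}

Let $V\subset Y_m$ be an invariant subvariety of codimension $j$. For $s\in\A^1$ consider jets on $m\{t^2=s\}+n|D|$. When $s\ne0$, impose $\langle V\rangle$ at both square roots of $s$. Let $V^{(2)}_\gamma$ be the closure of the resulting family. It is $T$-invariant and flat over $\A^1$, where $s$ has weight $2$. Its fibres at $s=0$ form a $\cZ$-sheaf $\mathcal S_V$. The cycle of this sheaf has length $2m$ and codimension $2j$, and we denote it by $\Sq V$.

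The $\mu_2$-equivariant Euler characteristics of the fibres at $s=0$ and $s=1$ agree. Comparing \eqref{eq-pairing} with \eqref{eq-Theta}, we find
\begin{equation}\label{eq-square}
J(\mathcal S_V)\equiv\Theta(\cO_{\langle V\rangle})\pmod{(q+1)M},\qquad r=2.
\end{equation}

\section{The structure of the module $M$}\label{sec-module}

\subsection{Reduction to the hypergeometric module}

Let $x=(-1)^{ej}\eps^\gamma Q^eP^j$ with $\gamma\ne0$ and $j\ge0$. Consider the operator on $\cV$ given by
\[
U_x=\exp\Bigl(-\sum_{s\ge1}\frac{x^s}{s(1-q^s)}\Bigr).
\]

\begin{lemma}\label{lem-dilog}
For $c\in\Z_{(2)}$, conjugation by $U_x^c$ is an automorphism $\alpha$ of $\cD$. It fixes $R[[\eps]]$, is the identity modulo $\eps$, and commutes with every $\Psi^r$.
\end{lemma}
\begin{proof}
Let $X$ be one of $P,P_i,Q$, so that $Xx=q^mxX$ for some integer $m$. Since $U_x/U_{qx}=1-x$, we have
\[
\alpha(X)=\prod_{0\le s<m}(1-q^sx)^c\cdot X,
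\]
with the usual convention for $m<0$. This lies in $\cD$, since $\binom cs\in\Z_{(2)}$. At $q=1$ it equals $(1-x)^{cm}X$. At $q=\zeta$ we get $\alpha(X^r)=(1-x^r)^{cm}X^r$. Finally $x^r=\Psi^r(x)$ at $q=\zeta$, because reordering the factors of $x^r$ produces the sign $\zeta^{ejr(r-1)/2}=(-1)^{ej}$.
\end{proof}

\begin{proposition}\label{prop-trivial}
There is an $\fm$-adically convergent product $U$ of operators $U_x^c$ such that $UM=\cD I$.
\end{proposition}
\begin{proof}
We use only three properties of the pair $(M,J)$. The elements $J,\dots,P^dJ$ are a $\Lambda$-basis of the $\cD$-module $M\subset\cV$; we have $J\equiv I$ modulo $\eps$; and the Adams relation holds. By Lemma \ref{lem-dilog} and successive approximation in $\eps$, these properties survive applying $U_x^c$. They also survive changing $J$ by an element of $\eps M$.

Suppose that $v=J-I$ lies in $\fm^b\cV$. Let $\mu=Q^e\eps^\gamma$ satisfy $e+|\gamma|=b$ and $v_\mu\ne0$, and choose $i$ with $\gamma_i>0$. The element $(P_i-1)J=(P_i-1)v$ lies in $M\cap\fm^b\cV=\fm^bM$. Hence
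\[
(q^{\gamma_i}-1)v_\mu\in R[p],
\]
and some operator $P_i-1-X$ with $X\in\fm^b\cD$ kills $J$. The Adams relation now gives $(P_i^r-1)J\in\Phi_rM+\fm^{rb}M$. Therefore
\[
(q^{r\gamma_i}-1)v_\mu\in\Phi_rR[p].
\]
As $\Phi_r$ divides $q^{r\gamma_i}-1$ exactly once, $v_\mu$ has no pole along $\Phi_r$. Up to a unit of $R$, the polynomial $q^{\gamma_i}-1$ is a product of $q-1$ and some of the $\Phi_r$. We conclude that
\[
v_\mu=\frac{\sum_jc_jp^j}{1-q}+w(p),\qquad c_j\in\Z_{(2)},\quad w\in R[p].
\]
Replacing $J$ by $(1-\mu\,w(P))J$ removes the second term. Applying the operators $U_x^{\pm c_j}$, with $x=\pm\mu P^j$, removes the first. After doing this for every such $\mu$, we have $J-I\in\fm^{b+1}\cV$. The proposition follows in the limit.
\end{proof}

\subsection{A functional modulo $2$}

\begin{proposition}\label{prop-sigma}
There is a $\Lambda$-linear map $\sigma\colon M\to\Lambda/(1-q^2)$ with $\sigma(J)=1$ and $\sigma(P^jJ)\equiv1$ modulo $\eps$. Its values $\sigma_\pm\colon M\to\Z_{(2)}[[Q,\eps]]$ at $q=\pm1$ have the following properties.

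1) The map $X\mapsto\sigma_+(XJ)$ is a ring homomorphism, and $\sigma_-(\Psi^2(X)J)=\Psi^2(\sigma_+(XJ))$.

2) The series $\lambda=\sigma_+(\theta J)$ has order $\ge1$.
\end{proposition}
\begin{proof}
The module $\cD I$ is the quotient of $\cD$ by the closed left ideal generated by $L$ and the $P_i-1$. Make $\cN=\Lambda/(1-q^2)$ into a $\cD$-module, with $P$ and $P_i$ multiplying $Q^e\eps^\gamma$ by $q^e$ and $q^{\gamma_i}$. In $\cN$ we have
\[
L\cdot1=-Q(1+q+q^2)(1-q)(1-q^2)=0.
\]
So $\cN$ is a quotient of $\cD I$. By Proposition \ref{prop-trivial}, the twist of $\cN$ by the automorphism $\alpha(X)=UXU^{-1}$ is a quotient of $M$. Since $\alpha$ fixes $R[[\eps]]$ and is the identity modulo $\eps$, this twist is free of rank one over $\Lambda/(1-q^2)$ on the image of $J$. This defines $\sigma$.

1) The first claim holds because $\cD/(q-1)$ is commutative. The annihilator of $\cN/(q-1)$ in this ring is generated by $P-1$ and the $P_i-1$. Their images under $\Psi^2$ kill $\cN/(q+1)$. This property is preserved by $\alpha$. Applying it to $X-\sigma_+(XJ)$ gives the second claim.

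2) Write $M/(q-1)M=\Z_{(2)}[[Q,\eps]][\theta]/(W)$, with $W$ monic of degree $d+1$. The coefficient of $\theta^i$ in $W$ has order $\ge d+1-i$. At $q=1$ the operator $L$ is divisible by $\theta^2$, so $\cD I/(q-1)$ has a quotient ring of rank two defined by $\theta^2=0$. Twisting it by $\alpha$, we get a quotient ring of $M/(q-1)M$ which is free on $1,\theta$, and in which the kernel of $\sigma_+$ has square zero. So $(\theta-\lambda)^2$ divides $W$, and $W'(\lambda)=0$.

At $\eps=0$ we have $\lambda=0$, and $W''(0)$ equals $-54Q$ plus higher powers of $Q$. Argue by induction on the degree in $\eps$. The equation $W'(\lambda)=0$ shows that each homogeneous part of $\lambda$, multiplied by $W''(0)|_{\eps=0}$, has order $\ge d$. Since $\deg Q=d-1$, that part has order $\ge1$.
\end{proof}

The essential point of the next statement is that no negative powers of $z$ occur in it.

\begin{theorem}\label{thm-functional}
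There is a $\Z_{(2)}[z][[Q,\eps]]$-linear map
\[
\bar\sigma\colon\bar M\to\F_2[z][[Q,\eps]]
\]
with $\bar\sigma(\bar J)=1$ and $\bar\sigma(v)\equiv v|_{h=0}$ modulo $\fm$. For every invariant subvariety $V\subset Y_m$ it satisfies
\begin{equation}\label{eq-frob}
\bar\sigma\bigl(\bar J(\Sq V)\bigr)=\Bigl(\bar\sigma\bigl(\bar J\langle V\rangle\bigr)\big|_{z=0}\Bigr)^2.
\end{equation}
\end{theorem}
\begin{proof}
Say that a series in $\Q[[Q,\eps]]$ has \emph{$2$-order} $\ge j$ if each of its terms $c\mu$ satisfies $\operatorname{ord}_2(c)+\deg\mu\ge j$. Its leading term is a homogeneous element of $\F_2[z^{\pm1}][[Q,\eps]]$, where $z$ stands for the class of $2$. The substitution $q=-1$ sends $1-q$ to $2$. So it takes elements of $\Lambda$ of order $\ge j$ to series of $2$-order $\ge j$, and it reduces their leading terms modulo $2$.

We claim that $\sigma_-(\theta^jJ)$ has $2$-order $\ge j$. The operator $\Pi=(1-P)(1-qP)$ raises the order by two, and equals $\Psi^2(\theta)$ at $q=-1$. Write $\Pi^iJ=\sum_jb_{ij}\theta^jJ$ for $0\le i\le d$. Proposition \ref{prop-sigma} gives
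\[
2^{-2i}\Psi^2(\lambda)^i=\sum_j\bigl(2^{j-2i}b_{ij}|_{q=-1}\bigr)\cdot2^{-j}\sigma_-(\theta^jJ).
\]
The left side and the entries in parentheses have $2$-order $\ge0$. Modulo $\fm$ these entries form a unipotent triangular matrix, since $1-p^2=(1-p)(2-(1-p))$. So the entries of the inverse matrix also have $2$-order $\ge0$, and the claim follows.

Define $\bar\sigma(\bar\theta^j\bar J)$ to be the leading term of $\sigma_-(\theta^jJ)$ in degree $j$. It has no negative powers of $z$, because $\sigma_-$ takes values in $\Z_{(2)}[[Q,\eps]]$. The first two properties of $\bar\sigma$ follow from those of $\sigma$.

Let $V$ have codimension $j$, and put $v=J(\cO_{\langle V\rangle})$. By \eqref{eq-square}, Theorem \ref{thm-adams} and Proposition \ref{prop-sigma},
\[
\sigma_-(J(\mathcal S_V))=\Psi^2(\sigma_+(v)).
\]
The series $\sigma_+(v)$ has order $\ge j$, and is congruent to $\sigma_-(v)$ modulo $2$. So its part of degree $j$ reduces to $\bar\sigma(\bar J\langle V\rangle)|_{z=0}$. Taking leading terms in degree $2j$ gives \eqref{eq-frob}.
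\end{proof}

\section{The local conditions of a ruling}\label{sec-ruling}

We now assume in addition that $Y$ is ruled.

\subsection{Construction}

After shrinking the base of the ruling, we have a birational morphism $\phi\colon X=B\times\P^1\to Y$ with $B$ smooth and quasi-projective. Choose a projective closure $\bar B$ containing no lines, and embed $\bar X=\bar B\times\P^1$ in $\P^N$ by the Segre map. The only lines on $\bar X$ are the fibres over $\bar B$.

The inverse of $\phi$ is given by a tuple $\psi=(\psi_0,\dots,\psi_N)$ of forms of some degree $a$. The tuple $\psi\circ\phi$ is the tuple of coordinates on $X$, multiplied by the equation of a divisor $E=\sum_{i=0}^la_iE_i$, with the $E_i$ prime. Multiplying $\psi$ by a suitable form, we arrange that $E_0=B\times\{\infty\}$, and that the Jacobian divisor of $\phi$ is $\sum k_iE_i$ with $0\le k_i\le a_i$. Fix $n\ge2\max a_i+2$. For a coloured divisor $D$, let $g$ be the equation of $\sum a_iD_i$, taken monic when $D\subset\A^1$.

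Let $\cX_\gamma$ be the scheme of pairs $(D,u)$, where $u\colon n|D|\to X$ is a morphism with $u^{-1}(E_i)=D_i$ for all $i$. Composition with $\phi$ maps $\cX_\gamma$ to $\bar\fJ_\gamma$.

\begin{lemma}\label{lem-Z}
The image $\cZ^\circ_\gamma$ of $\cX_\gamma$ is smooth and locally closed, of codimension $\sum(k_i+1)\gamma_i$. The closures $\cZ_\gamma$ form a system of local conditions. Every point $(D,f)$ of $\cZ_\gamma$ satisfies:
\begin{equation}\label{eq-Z}
g\text{ divides }\psi(f),\text{ and }\psi(f)/g\text{ maps }D_i\text{ to the affine cone over }\bar E_i.
\end{equation}
\end{lemma}
\begin{proof}
In the smooth scheme of all pairs $(D,u)$, the scheme $\cX_\gamma$ is locally defined by the $|\gamma|$ equations $u(D_i)\subset E_i$. They are independent, as one sees by extending $u$ to a formal neighbourhood and moving only $D$. So $\cX_\gamma$ is smooth, of codimension $|\gamma|$.

Put $\Delta'=n|D|-\sum a_iD_i$, and define $\cX'_\gamma$ in the same way with $\Delta'$ in place of $n|D|$. Since $2\Delta'\ge n|D|$, the morphism $\cX_\gamma\to\cX'_\gamma$ is an affine bundle, and $u\mapsto\phi\circ u$ is affine linear on its fibres. The linear part is $u^*d\phi$ reduced modulo $g$. Its corank is constant and equal to $\sum k_i\gamma_i$, because the determinant of $u^*d\phi$ has divisor $\sum k_iD_i\le\sum a_iD_i$. Hence the image of $\cX_\gamma$ in $\cX'_\gamma\times_{\bar S_\gamma}\bar\fJ_\gamma$ is an affine subbundle over $\cX'_\gamma$, of dimension $\dim\cX_\gamma-\sum k_i\gamma_i$.

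The projection of this image to $\bar\fJ_\gamma$ is an immersion, since $u|_{\Delta'}$ is recovered from $f=\phi\circ u$ as $\psi(f)/g$. This proves the first assertion. Invariance and factorization pass from $\cX_\gamma$ to $\cZ_\gamma$. Condition \eqref{eq-Z} is closed and holds on $\cZ_\gamma^\circ$.
\end{proof}

\subsection{Quasimaps through a general point}

Fix a general point $y\in Y$ and put $x=\psi(y)\in X\setminus E$. In the closure $\Gamma\subset Y\times\bar X$ of the graph of $\psi$, the only point over $x$ is $(y,x)$.

\begin{definition}
Let $\kappa\le m$ be an integer. A $\cZ$-cycle of length $m$ has contact $\kappa$ if $\psi(f)/(t^\kappa g)$ has no poles at any point $(D,f)$ of its support. We write $\bar M^\kappa\subset\bar M$ for the closed $\Z[z,\bar\theta,\bar\theta_i]$-submodule generated by the series $\bar J(A)$ of all such cycles, of all lengths $m\ge\kappa$.
\end{definition}

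Contact $\kappa+1$ implies contact $\kappa$, and $\bar J\in\bar M^0$. Let $Y_m^\kappa\subset Y_m$ be the locus where $\psi(f)$ vanishes to order at least $\kappa$. If $V\subset Y_m^\kappa$, then $\langle V\rangle$ has contact $\kappa$. Put
\[
\rho(Q^e\eps^\gamma)=ae-\sum a_i\gamma_i,\qquad
\tau(v)=\frac{v|_{h=0}}{\bar J|_{h=0}}\in\Q[z^{\pm1}][[Q,\eps]].
\]

Setting $h=0$ amounts to restricting to the \emph{based} quasimaps $f=yt^e+\cdots$, which take the value $y$ at $\infty$. The based pairs $(f,D)$ with $D\in S_\gamma$ form an affine $T$-scheme. Its only fixed point is $o=(yt^e,\gamma[0])$. The coefficient of $Q^e\eps^\gamma$ in $\bar J(A)|_{h=0}$ is the component at $o$ of a class on the preimage of the support of $A_\gamma$.

\begin{lemma}\label{lem-tau}
Let $v\in\bar M^\kappa$. Then $\tau(v)_\mu=0$ if $\rho(\mu)<\kappa$, and $\tau(v)_\mu\in\Z_{(2)}[z^{\pm1}]$ if $\rho(\mu)\le\kappa+1$. Moreover $\bar J|_{h=0}-1$ involves only monomials with $\rho\ge1$.
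\end{lemma}
\begin{proof}
Let $A$ have contact $\kappa$, and let $(f,D)$ be a based pair over its support. Then $u=\psi(f)/(t^\kappa g)$ is a polynomial of degree $\rho(\mu)-\kappa$ with leading coefficient $\psi(y)$. So there are no such pairs if $\rho(\mu)<\kappa$.

Suppose that $u=\psi(y)t^{\rho(\mu)-\kappa}$. Then $f$ is $y$ times a scalar polynomial. By factorization, \eqref{eq-Z} holds at the points of $D$ other than $0$. Since $x\notin\bar E_i$, there are no such points. It follows that $(f,D)=o$.

When $\deg u\le1$, this applies to every $\mu_2$-fixed pair. So the coefficient of $\mu$ in $\bar J(A)|_{h=0}$ is $2$-integral by Lemma \ref{lem-mu2}. For $A=[\cZ]$, condition \eqref{eq-Z} holds at $0$ as well, and $\rho(\mu)=0$ forces $D=0$ and $e=0$. This proves the last assertion, and allows us to divide by $\bar J|_{h=0}$. Finally, at $h=0$ the operators $\bar\theta$ and $\bar\theta_i$ multiply each coefficient by an integer multiple of $z$.
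\end{proof}

\begin{lemma}\label{lem-line}
There is a monomial $\mu$ with $\rho(\mu)=1$ and $\tau(\bar\theta_0\bar J)_\mu=\pm1/z$.
\end{lemma}
\begin{proof}
Let $\ell$ be the fibre of $X\to B$ through $x$. Take $\mu=Q^e\eps^\gamma$ with $e=\ell\cdot\phi^*h$ and $\gamma_i=\ell\cdot E_i$. Then $\rho(\mu)=1$, $\gamma_0=1$ and $\deg\mu=-K_X\cdot\ell=2$.

We have $\bar\theta_0\bar J=\bar J(A)$, where $A$ is the divisor $\{0\in D_0\}$ on $\cZ$. By the last assertion of Lemma \ref{lem-tau}, $\tau(\bar\theta_0\bar J)_\mu$ is the coefficient of $\mu$ in $\bar J(A)|_{h=0}$. It comes from a class of dimension one, supported on the based pairs $(f,D)$ that lie over $\cZ_\gamma$ and have $D_0=[0]$.

For such a pair, $u=\psi(f)/g$ has degree one. If $u$ has a base point, then by \eqref{eq-Z} all of $D$ lies at this point. The point is then $0$, and $(f,D)=o$. Otherwise $u$ parametrizes a line through $x$, which must be $\ell$. Comparing degrees and using \eqref{eq-Z}, we get $f=\phi\circ u$ and $D_i=u^{-1}(E_i)$. So the pair lies over the smooth locus $\cZ^\circ_\gamma$.

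Over $\cZ_\gamma^\circ$, the formulas $u=\psi(f)/g$ and $f=\phi\circ u$ are mutually inverse in families. Away from $o$, our locus is therefore the scheme of maps $u\colon\P^1\to X$ of degree one with $u(\infty)=x$ and $u(0)\in E_0$. This is a single reduced free $T$-orbit. It has the expected dimension, so our class is the fundamental class of its closure. The normalization of that closure is $\A^1$ with weight $\pm1$, which gives $\pm1/z$.
\end{proof}

\subsection{Squares and contact}

\begin{lemma}\label{lem-small}
Let $m>\kappa\ge0$. Let $V\subset Y_m^\kappa$ be an invariant subvariety lying over a closed subset $Y'\subset Y$ with $y\notin Y'$. Then:

1) $\tau(\bar J\langle V\rangle)_\mu=0$ whenever $\rho(\mu)\le\kappa$;

2) $\Sq V$ has contact $2\kappa$, and $\tau(\bar J(\Sq V))_\mu\equiv0\pmod2$ whenever $\rho(\mu)\le2\kappa+1$.
\end{lemma}
\begin{proof}
Let $X'\subset\bar X$ be the image of the part of $\Gamma$ over $Y'$. It is closed and does not contain $x$. On $V$, the value of $\psi(f)/t^\kappa$ at $0$ lies in the affine cone over $X'$, as one sees by extending $f$ to an arc. Passing to closures, we get the same for the value of $\psi(f)/(t^\kappa g)$ at $0$, everywhere on $V_\gamma$.

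1) If $\rho(\mu)=\kappa$, then for a based pair this value is $\psi(y)$. So no based pair lies over $V_\gamma$.

2) On the family $V^{(2)}_\gamma$ of Section \ref{subsec-square}, the quotient $u=\psi(f)/((t^2-s)^\kappa g)$ has no poles. Thus $\Sq V$ has contact $2\kappa$. Consider a $\mu_2$-fixed based triple $(f,D,s)$ over this family. As $\deg u\le1$, we have $u=\psi(y)t^{\deg u}$. If $s\ne0$, the value of $u$ at $\sqrt s$ contradicts the first paragraph. So $s=0$, and $(f,D)=o$ as in Lemma \ref{lem-tau}.

By Lemma \ref{lem-mu2}, the class pulled back from the total space $V_\gamma^{(2)}$ has a $2$-integral component at this point. Passing to the fibre $s=0$ multiplies the component by $\pm2z$.
\end{proof}

\begin{lemma}\label{lem-span}
Let $\kappa'=\max(0,\lceil\kappa/2\rceil)$ and $m>\kappa'$. Let $V$ run over a set of invariant subvarieties generating $CH(Y_m^{\kappa'})$. Then the cycles $(\Sq V)_0|_{Y_{2m}}$ generate $(CH^T(Y_{2m}^\kappa)/2)[z^{-1}]$ over $\F_2[z^{\pm1}]$.
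\end{lemma}
\begin{proof}
Consider the family, over $s\in\A^1$, of morphisms $f\colon m\{t^2=s\}\to Y$ with $\psi(f)$ divisible by $(t^2-s)^{\kappa'}$. Its $\mu_2$-fixed points are the jets in the variable $t^2-s$, and they form $Y_m^{\kappa'}\times\A^1$. At $s=0$ they also make up the $\mu_2$-fixed locus of $Y_{2m}^\kappa$.

By Lemma \ref{lem-mu2} and homotopy invariance, the fibres of $V_0^{(2)}$ at $s=0$ and $s=1$ correspond to one and the same element $\xi_V\in CH(Y_m^{\kappa'})\otimes\F_2[z^{\pm1}]$. The fibre at $s=1$ is $V\times V$, with $\mu_2$ exchanging the factors. Its fixed locus is the image of $V$ under a change of the local coordinate. This image is rationally equivalent to $V$, as coordinate changes form a connected linear group. Computing on the smooth locus of $V$, we find that $\xi_V$ is $z^{-\dim V}[V]$ plus a combination of cycles of smaller dimension. The lemma follows by induction on dimension.
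\end{proof}

\section{Irrationality of cubic hypersurfaces}\label{sec-rational}

We keep the setting of Section \ref{sec-ruling}, and compare the two functionals.

\begin{proposition}\label{prop-compare}
If $v\in\bar M^\kappa$ and $\rho(\mu)\le\kappa+1$, then $\bar\sigma(v)_\mu\equiv\tau(v)_\mu\pmod2$.
\end{proposition}
\begin{proof}
We use induction on $e+|\gamma|$, where $\mu=Q^e\eps^\gamma$, for all $\kappa$ at once. The case $\mu=1$ is part of Theorem \ref{thm-functional}. Let $\mu\ne1$, and consider the $\Z[z]$-linear map
\[
\delta\colon\bar M^\kappa\to\F_2[z^{\pm1}],\qquad\delta(v)=\bar\sigma(v)_\mu-\tau(v)_\mu.
\]
It is defined by Lemma \ref{lem-tau}. By induction it vanishes on those elements that lie in
\[
\bar M_+=Q\bar M^{\kappa-a}+\sum_i\eps_i\bar M^{\kappa+a_i}.
\]

\emph{Step 1: reduction to $Y_m^\kappa$.} We apply Lemma \ref{lem-cycles} and the rules \eqref{eq-rules} to cycles of contact $\kappa$. Pullback by $\pi$ lets us make the length as large as we wish. A cycle in the image of $\iota_{i*}$ has its series in $\eps_i\bar M^{\kappa+a_i}$. A cycle on $\fJ'$ has its series in $Q\bar M^{\kappa-a}$, because $\psi(tf)=t^a\psi(f)$. So, modulo $\bar M_+$, the series $\bar J(A)$ depends only on the cycle $A_0|_{Y_m}$.

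For $V\subset Y_m^\kappa$, the series $\bar\theta\bar J\langle V\rangle$ and $\bar\theta_i\bar J\langle V\rangle$ again come from $\cZ$-cycles. These are the divisor of a coordinate of $f(0)$ and the divisor $\{0\in D_i\}$. Hence it suffices to prove that $\delta(\bar J\langle V\rangle)=0$ for all invariant $V\subset Y_m^\kappa$. This value does not change when $V$ is replaced by its preimage in $Y_{m+1}$.

A rational eigenfunction on $V$ pulls back to each $V_\gamma$. Its divisors form a $\cZ$-cycle, whose series is $\bar J\langle V\rangle$ times the Chern class of the character. So $V\mapsto\delta(\bar J\langle V\rangle)$ factors through $CH^T(Y_m^\kappa)$, and then through $(CH^T(Y_m^\kappa)/2)[z^{-1}]$.

\emph{Step 2: squares.} By Lemma \ref{lem-span}, it remains to show that $\delta(\bar J(\Sq V))=0$ for a set of generators $V$ of $CH(Y_m^{\kappa'})$, with $m$ large. If $\kappa'>0$, every $V$ lies over the base locus of $\psi$, which does not contain $y$. If $\kappa'=0$, then by the moving lemma we may take $Y_m$ and the preimages of subvarieties of $Y$ not containing $y$. For $V=Y_m$ the series $\bar J(\Sq V)$ is congruent to $\bar J$ modulo $\bar M_+$, and $\delta(\bar J)=0$.

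In all the other cases Lemma \ref{lem-small} applies. Since $\rho(\mu)\le2\kappa'+1$, it gives $\tau(\bar J(\Sq V))_\mu\equiv0$. By \eqref{eq-frob}, $\bar\sigma(\bar J(\Sq V))_\mu$ vanishes unless $\mu=\nu^2$, and in that case it equals $\bar\sigma(\bar J\langle V\rangle)_\nu|_{z=0}$. But then $\rho(\nu)\le\kappa'$. By induction and Lemma \ref{lem-small},
\[
\bar\sigma(\bar J\langle V\rangle)_\nu\equiv\tau(\bar J\langle V\rangle)_\nu=0.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm-main}
Let $Y$ be a smooth cubic hypersurface of dimension $d\ge3$ over a field of characteristic different from two. If $Y$ is ruled, and in particular if $Y$ is rational, then $Y$ is special.
\end{theorem}
\begin{proof}
We may assume that the field is algebraically closed. Suppose that $Y$ is ruled and not special. Apply Proposition \ref{prop-compare} to $\bar\theta_0\bar J\in\bar M^0$ and to the monomial of Lemma \ref{lem-line}. We obtain $\bar\sigma(\bar\theta_0\bar J)_\mu=1/z$. By Theorem \ref{thm-functional} this coefficient lies in $\F_2[z]$, a contradiction.
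\end{proof}

\begin{corollary}\label{cor-main}
Let $k$ be an algebraically closed field of characteristic different from two.

1) No smooth cubic hypersurface of odd dimension $d\ge3$ over $k$ is ruled.

2) If $k$ is uncountable, a very general cubic hypersurface of even dimension $d\ge4$ over $k$ is not ruled.
\end{corollary}
\begin{proof}
In 1), the even $\ell$-adic cohomology is spanned by powers of $h$, by the weak Lefschetz theorem and duality. In 2), the Noether--Lefschetz theorem \cite{Del} says that the class of every algebraic cycle on the geometric generic cubic is a multiple of a power of $h$. A very general cubic is isomorphic, as a scheme, to the geometric generic one. In both cases $Y$ is not special, and Theorem \ref{thm-main} applies.
\end{proof}

\begin{thebibliography}{KKPY}
\bibitem[BL]{BL} S. Bai, J. H. Lee, \emph{Quantum Adams operations in quasimap K-theory}, preprint (2025).
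\bibitem[BD]{BD} A. Beilinson, V. Drinfeld, \emph{Chiral algebras}, AMS Colloq. Publ. 51 (2004).
\bibitem[BBPZ]{BBPZ} C. B\"ohning, H.-C. Graf von Bothmer, A. Pirutka, Z. Zhang, \emph{Stable irrationality of quartic hypersurfaces}, arXiv:2611.15702.
\bibitem[Bor]{Bor} L. Borisov, \emph{The class of the affine line is a zero divisor in the Grothendieck ring}, J. Algebraic Geom. 27 (2018).
\bibitem[Bri]{Bri} M. Brion, \emph{Equivariant Chow groups for torus actions}, Transform. Groups 2 (1997).
\bibitem[Bro]{Bro} P. Brosnan, \emph{Steenrod operations in Chow theory}, Trans. Amer. Math. Soc. 355 (2003).
\bibitem[CKM]{CKM} I. Ciocan-Fontanine, B. Kim, D. Maulik, \emph{Stable quasimaps to GIT quotients}, J. Geom. Phys. 75 (2014).
\bibitem[Ciu]{Ciu} T. Ciurca, \emph{Prym varieties and cubic threefolds over $\Z$}, preprint (2024).
\bibitem[CG]{CG} C. H. Clemens, P. Griffiths, \emph{The intermediate Jacobian of the cubic threefold}, Ann. of Math. 95 (1972).
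\bibitem[Del]{Del} P. Deligne, \emph{Le th\'eor\`eme de Noether}, SGA 7 II, Expos\'e XIX, Lecture Notes in Math. 340 (1973).
\bibitem[DL]{DL} J. Denef, F. Loeser, \emph{Germs of arcs on singular algebraic varieties and motivic integration}, Invent. Math. 135 (1999).
\bibitem[EG]{EG} D. Edidin, W. Graham, \emph{Equivariant intersection theory}, Invent. Math. 131 (1998).
\bibitem[EGS]{EGS} P. Engel, O. de Gaay Fortman, S. Schreieder, \emph{Matroids and the integral Hodge conjecture for abelian varieties}, arXiv:2507.15704.
\bibitem[FG]{FG} V. Fock, A. Goncharov, \emph{Cluster ensembles, quantization and the dilogarithm}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).
\bibitem[GS]{GS} S. Galkin, E. Shinder, \emph{The Fano variety of lines and rationality problem for a cubic hypersurface}, arXiv:1405.5154.
\bibitem[Gi1]{Giv1} A. Givental, \emph{Equivariant Gromov--Witten invariants}, Internat. Math. Res. Notices (1996).
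\bibitem[Gi2]{Giv2} A. Givental, \emph{Permutation-equivariant quantum K-theory VIII. Explicit reconstruction}, preprint (2015).
\bibitem[GT]{GT} A. Givental, V. Tonita, \emph{The Hirzebruch--Riemann--Roch theorem in true genus-0 quantum K-theory}, MSRI Publ. 62 (2014).
\bibitem[GP]{GP} T. Graber, R. Pandharipande, \emph{Localization of virtual classes}, Invent. Math. 135 (1999).
\bibitem[Gu]{Gue} J. Gu\'er\'e, \emph{Integral Hodge structures and atoms of fourfolds}, arXiv:2610.40811.
\bibitem[Has]{Has} B. Hassett, \emph{Special cubic fourfolds}, Compositio Math. 120 (2000).
\bibitem[Hot]{Hot} J. Hotchkiss, \emph{The rationality problem for hypersurfaces of degree at least five}, arXiv:2610.10509.
\bibitem[KKPY]{KKPY} L. Katzarkov, M. Kontsevich, T. Pantev, T. Y. Yu, \emph{Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.
\bibitem[Kh]{Kh} A. Khan, \emph{K-theory and G-theory of derived algebraic stacks}, Jpn. J. Math. 17 (2022).
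\bibitem[Kol]{Kol} J. Koll\'ar, \emph{Nonrational hypersurfaces}, J. Amer. Math. Soc. 8 (1995).
\bibitem[Man]{Man} C. Manolache, \emph{Virtual pull-backs}, J. Algebraic Geom. 21 (2012).
\bibitem[Mur]{Mur} J. P. Murre, \emph{Reduction of the proof of the non-rationality of a non-singular cubic threefold to a result of Mumford}, Compositio Math. 27 (1973).
\bibitem[OAI]{OAI} OpenAI, \emph{Irrational cubic fourfolds with geometric K3 categories}, preprint (2026), github.com/openai/math.
\bibitem[Qu]{Qu} F. Qu, \emph{Virtual pullbacks in K-theory}, Ann. Inst. Fourier 68 (2018).
\bibitem[Sch]{Sch} S. Schreieder, \emph{Stably irrational hypersurfaces of small slopes}, J. Amer. Math. Soc. 32 (2019).
\bibitem[SW]{SW} P. Seidel, N. Wilkins, \emph{Covariant constancy of quantum Steenrod operations}, J. Fixed Point Theory Appl. 24 (2022).
\bibitem[Th]{Th} R. W. Thomason, \emph{Une formule de Lefschetz en K-th\'eorie \'equivariante alg\'ebrique}, Duke Math. J. 68 (1992).
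\bibitem[TZ]{TZ} Yu. Tschinkel, Z. Zhang, \emph{Universal torsors over quartic del Pezzo surfaces and stable rationality}, arXiv:2608.20029.
\end{thebibliography}
\end{document}
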